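# Infinite-time blow-up by Cherenkov radiation for the energy-critical NLS system with quadratic interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quadratic nonlinear Schrödinger system in dimension six, just above the ground state energy and without symmetry. Under the mass-resonance condition $\kappa=\frac12$, the ground state can travel at any constant speed. We prove that for every other $\kappa$ outside a discrete set, which does not meet $[\frac12,2]$, a slowly moving ground state can radiate away all of its mass and concentrate in infinite time, at an explicit rate $\lambda(t)\sim t^{-\beta(\kappa)}$. The data may be Schwartz and arbitrarily close to the ground state. The behavior persists under perturbation, after adjusting one real parameter.

## 1. Introduction

We consider the system
$$i\partial_tu+\Delta u+\bar uv=0,\qquad i\partial_tv+\kappa\Delta v+u^2=0,\qquad (t,x)\in\mathbb R\times\mathbb R^6,$$
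where $\kappa>0$. It arises in the study of laser–plasma interaction. Put $\sigma=1/\kappa$ and replace $u$ by $\sqrt\kappa\,u$. Then $U=(u,v)$ solves
$$iD\,\partial_tU+\Delta U+N(U)=0,\qquad D=\operatorname{diag}(1,\sigma),\quad N(U)=(\bar uv,u^2).\tag{1.1}$$
Let $\Gamma=\operatorname{diag}(1,2)$, $\langle F,G\rangle=\operatorname{Re}\int F_1\bar G_1+\frac12F_2\bar G_2$ and $H(U)=\langle\nabla U,\nabla U\rangle$. The flow conserves the energy, the mass and the momentum:
$$E=\tfrac12H(U)-\tfrac12\operatorname{Re}\int u^2\bar v,\qquad M=\tfrac12\langle D\Gamma U,U\rangle,\qquad P=\tfrac12\langle iDU,\nabla U\rangle .$$
Phase rotations, dilations and translations act by
$$\mathcal T_{\theta,\lambda,X}F=e^{i\theta\Gamma}\lambda^{-2}F\Big(\frac{\cdot-X}{\lambda}\Big),$$
and they preserve $E$ and $H$. The ground state is
$$\mathbf Q=(Q,Q),\qquad Q(x)=\big(1+|x|^2/24\big)^{-2},\qquad \Delta Q+Q^2=0 .$$

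Gao, Meng, Xu and Zheng [8] studied the dynamics below the energy of $\mathbf Q$. Ardila, Cely and Meng [1], following Duyckaerts and Merle [5], treated the threshold. Their results include the following.

**Theorem 1.1** ([1, 8]). *Let $\kappa>0$, and let $U$ be a radial solution with $E(U)\le E(\mathbf Q)$ and $H(U(0))\le H(\mathbf Q)$. Then $U$ is global. In each time direction, it either scatters or converges exponentially to a fixed $\mathcal T_{\theta,\lambda,0}\mathbf Q$.*

This picture does not depend on $\kappa$. Yet the system is Galilean invariant only under the *mass-resonance condition* $\kappa=\frac12$, in which case it has the traveling waves
$$e^{i(b\cdot x/2-|b|^2t/4)\Gamma}\,\mathbf Q(x-bt),\qquad b\in\mathbb R^6 .$$
A recurring question is whether this condition only simplifies proofs or really affects the dynamics. Below the ground state, the known results show no effect [8, 9, 10, 11, 18]. In particular, Inui and Nishimura [11] recently removed the condition for non-radial data in dimension five. In dimensions at most five, traveling waves also exist without mass resonance [7].

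We show that in the energy-critical case the condition has a decisive effect, arbitrarily close to the threshold. Define
$$\iota=\frac{4}{\|Q\|_{L^2}^2}\int\partial_1Q\,(-\Delta+2Q)^{-1}\partial_1Q\,dx,\qquad
\varrho=\frac{3(1+\kappa)\max(1,2\kappa)}{2(1+\kappa)^2+\iota(1-2\kappa)^2},\qquad \beta=\frac1{8\varrho-6}.\tag{1.2}$$
By Lemma 3.3, $0<\iota<1$, and $\varrho>1$ whenever $\kappa\neq\frac12$. Thus $0<\beta<\frac12$. We write $S(t)=e^{itD^{-1}\Delta}$.

**Theorem 1.2.** *There is a set $\mathcal K\subset(0,\infty)$, disjoint from $[\frac12,2]$ and without accumulation points in $(0,\infty)$, with the following property. Let $\kappa\notin\mathcal K\cup\{\frac12\}$. There are a Schwartz function $Y$ and functions $Q_b\in C_c^\infty$, defined for small $b\in\mathbb R^6\setminus\{0\}$, such that $Q_b\to\mathbf Q$ in $H^1$ as $b\to0$ and the following holds.*

*For every sufficiently small $b_0\ne0$ and every $w$ with $\|w\|_{H^1}+\|\nabla w\|_{L^{3/2}}\le|b_0|^2$, there is $a_0\in\mathbb R$, $|a_0|\le|b_0|$, such that the solution of (1.1) with*
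$$U(0)=Q_{b_0}+w+a_0Y$$
*has these properties.*

1. *It exists for all $t\ge0$, and its $\dot H^1$ distance to the orbit of $\mathbf Q$ remains $O(|b_0|)$.*
2. *There are $U_+\in H^1$ and functions $\theta(t),\lambda(t),X(t)$ such that*
$$\big\|U(t)-\mathcal T_{\theta(t),\lambda(t),X(t)}\mathbf Q-S(t)U_+\big\|_{H^1}\to0\qquad\text{as }t\to\infty.$$
3. *There are $\lambda_\infty>0$ and $X_\infty\in\mathbb R^6\setminus\{0\}$ such that*
$$t^{\beta}\lambda(t)\to\lambda_\infty,\qquad t^{-(3+2\beta)/4}X(t)\to X_\infty .$$

No symmetry is imposed on $w$. The bubble keeps the energy $E(\mathbf Q)$, while its mass and its speed tend to zero. For example, $\frac16<\beta<\frac3{14}$ when $\kappa=1$.

**Corollary 1.3.** *Let $\kappa$ be as in Theorem 1.2 and let $\delta>0$. There are Schwartz data with $\|U(0)-\mathbf Q\|_{H^1}<\delta$ and $E(\mathbf Q)<E(U)<E(\mathbf Q)+\delta$ whose solution is global for $t\geq0$ and bounded in $H^1$. It scatters in $\dot H^s$ for $0\le s<1$, it does not scatter in $\dot H^1$, and $\|U(t)\|_{\dot H^s}\gtrsim t^{\beta(s-1)}$ for $s>1$.*

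For the scalar energy-critical equation, Nakanishi and Roy [17] classified the radial solutions slightly above the threshold in dimension three, leaving open the behavior of those that stay near the ground state. Concentrating one-bubble solutions are known in that dimension; see [19, 15]. In dimension six, Jendrej, Li and Xu [12] constructed two-bubble solutions. To our knowledge, Theorem 1.2 gives the first concentrating solutions of (1.1) near the ground state, and the first blow-up mechanism caused by the failure of mass resonance.

We do not prove that $\mathcal K$ is empty, nor that $a_0$ is unique. The set $\mathcal K$ consists of those $\kappa$ for which the linearized operator has an embedded eigenvalue.

The mechanism is as follows. A bubble of scale $\lambda$ and velocity $b/\lambda$ must rotate its phase with frequency $\nu|b|^2/\lambda^2$, where $\nu$ is fixed by a solvability condition. In the moving frame, the continuous spectra of the two components begin at the values $\nu=\frac14$ and $\nu=\frac\sigma8$. When $\kappa=\frac12$, all three numbers coincide. Otherwise $\nu$ lies strictly between the two thresholds, so exactly one component radiates. Computing the mass and momentum that it carries away gives
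$$(\lambda^2)'=-A|b|^4,\qquad(\lambda b)'=-\varrho A|b|^4\,b/\lambda,\qquad A>0,\tag{1.3}$$
and the solutions of (1.3) have the rates in Theorem 1.2.

Friction by Cherenkov radiation was established by Fröhlich and Gang [6] for a tracer particle coupled to a wave field. Here the particle is made of the field itself, and it is consumed. The idea of reading a modulation law from the flux through a distant sphere is due to Merle and Raphaël [16]. Our linear estimate inverts a convolution operator with compact kernel, in the spirit of Beceanu [2], and the unstable mode is handled by shooting as in [4]. For the scalar equation, Kim [14] excluded embedded eigenvalues by using the phase gradient. That quantity also appears in Appendix B, but the system has two further modes which require a separate argument.

### Outline

Section 2 contains the local theory, linear estimates and local conservation laws. Section 3 treats the linearized operator. In Section 4 we construct $Q_b$ and derive the modulation equations. Section 5 proves decay of the remainder, and Section 6 justifies (1.3). Section 7 completes the proofs. Appendices A and B exclude embedded eigenvalues.

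### Notation

We write $r=|x|$, $\Lambda=x\cdot\nabla+2$ and $\|F\|_{1,p}=\|\nabla F\|_{L^p}$. Thus $\|\mathcal T_{\theta,\lambda,X}F\|_{1,p}=\lambda^{6/p-3}\|F\|_{1,p}$. We fix a radial $\chi\in C_c^\infty(\{r<2\})$ with $\chi=1$ for $r\le1$. We write $F=\mathcal O(\langle x\rangle^{-k})$ if $F$ is smooth and $|\partial^jF|\lesssim_j\langle x\rangle^{-k-|j|}$ for all $j$. The diagonal entries of $D$ and $\Gamma$ are denoted by $d_j$ and $\Gamma_j$.

## 2. Preliminaries

### Local theory

By [8, Section 2], data in $\dot H^1$ give a unique maximal solution in $C_t\dot H^1\cap L^2_{t,\rm loc}\dot W^{1,3}$. It depends continuously on the data, and it continues as long as its $L^4_{t,x}$ norm is finite. If $U(0)\in H^1$, then $U\in C_tH^1$ and $M$ is conserved.

### Linear estimates

We use the dispersive estimate $\|S(t)\|_{L^{p'}\to L^p}\lesssim|t|^{6/p-3}$. We also use the Strichartz estimates [13]: if $V(t)=S(t-t_0)V_0+\int_{t_0}^tS(t-t')F(t')\,dt'$, then
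$$\|V\|_{L^\infty L^2\cap L^2L^3}\lesssim\|V_0\|_{L^2}+\|F\|_{L^1L^2+L^2L^{3/2}} .$$
If $h=\mathcal O(\langle x\rangle^{-2})$ and $2\le p\le4$, the inequalities of Hölder and Hardy give
$$\|hF\|_{1,2}\lesssim\|F\|_{1,p},\qquad\|hF\|_{1,p'}\lesssim\|F\|_{1,2}.\tag{2.1}$$

**Lemma 2.1.** *If $F=\mathcal O(\langle x\rangle^{-k})$ with $k\in\{2,3\}$, then $\|S(\tau)F\|_{1,4}\lesssim\langle\tau\rangle^{-(2k-1)/4}$.*

*Proof.* Split $F$ into pieces $F_l$ supported where $\langle x\rangle\sim2^l$. The embedding $\dot H^{5/2}\subset\dot W^{1,4}$ and the dispersive estimate give
$$\|S(\tau)F_l\|_{1,4}\lesssim\min\big(2^{-l(k-1/2)},\,2^{l(7/2-k)}|\tau|^{-3/2}\big).$$
Sum over $l\ge0$. ∎

Fix $1\le t_0<t_1$. All time intervals below are intersected with $[t_0,t_1]$. For $T\ge t_0$ put $I_T=[T,2T]$ and
$$[V]_T=\inf_{V=V_1+V_2}\Big(\|\nabla V_1\|_{(L^\infty L^2\cap L^2L^3)(I_T)}+T^{1/2}\|\nabla V_2\|_{L^\infty L^3(I_T)}\Big).$$
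In particular $\|\nabla V\|_{L^2L^3(I_T)}\lesssim[V]_T$.

**Lemma 2.2.** *With $V$ as in the Strichartz estimate,*
$$[V]_T\lesssim\|\nabla F\|_{(L^1L^2+L^2L^{3/2})([T/2,2T])}+T^{-1/2}\|\nabla F\|_{L^1L^{3/2}([t_0,T/2])}+\Big(\frac{t_0}T\Big)^{1/2}\big(\|V_0\|_{1,2}+\|V_0\|_{1,3/2}\big).$$
*In particular, if $V_0=0$, $c<\frac12$, and $\|\nabla F\|_{L^2L^{3/2}(I_T)}\lesssim T^{-c}$ for all $T\ge t_0$, then $[V]_T\lesssim T^{-c}$.*

*Proof.* Let $V_1$ contain the integral over $t'\ge T/2$, together with the free wave if $T\le2t_0$. Apply the Strichartz estimate to $V_1$, and the $L^{3/2}\to L^3$ decay to the rest. ∎

### Local conservation laws

The densities of $M$ and $P$ are $\mathfrak m=\frac12(|u|^2+\sigma|v|^2)$ and $\mathfrak p=\frac12\operatorname{Im}(\bar u\nabla u+\frac\sigma2\bar v\nabla v)$. For $\chi_R=\chi((x-X(t))/R)$, direct computation gives
$$\frac d{dt}\int\chi_R\mathfrak m=\int\nabla\chi_R\cdot\big(\operatorname{Im}(\bar u\nabla u+\bar v\nabla v)-X'\mathfrak m\big),\tag{2.2}$$
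$$\begin{aligned}\frac d{dt}\int\chi_R\mathfrak p_k={}&\sum_l\int\partial_l\chi_R\Big(\operatorname{Re}\big(\partial_k\bar u\,\partial_lu+\tfrac12\partial_k\bar v\,\partial_lv\big)-X_l'\mathfrak p_k\Big)\\&-\frac14\int\partial_k\Delta\chi_R\big(|u|^2+\tfrac12|v|^2\big)-\frac14\int\partial_k\chi_R\operatorname{Re}(u^2\bar v).\end{aligned}\tag{2.3}$$

## 3. Spectral properties of the linearized operator

Let $\mathcal L=-\Delta-N'(\mathbf Q)$ and $\mathcal H=-iD^{-1}\mathcal L$. The linearized equation is $\partial_t\varepsilon=\mathcal H\varepsilon$. For real $f,g$ we have $\mathcal L(f+ig)=L_Rf+iL_Ig$, where
$$L_Rf=(-\Delta f_1-Qf_1-Qf_2,\ -\Delta f_2-2Qf_1),\qquad L_Ig=(-\Delta g_1+Qg_1-Qg_2,\ -\Delta g_2-2Qg_1).$$
Both operators are symmetric for $\langle\cdot,\cdot\rangle$. They are diagonalized by the orthogonal splittings
$$f=f_+(1,1)+f_-(1,-2),\qquad g=g_+(1,2)+g_-(1,-1).\tag{3.1}$$
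On $f_+,f_-,g_+,g_-$ they act as $-\Delta-cQ$ with $c=2,-1,1,-2$ respectively.

Put $\xi=\log(r/\sqrt{24})$ and $q=r^2Q=6\operatorname{sech}^2\xi$. On functions $r^{-2}\phi(\xi)$ times a spherical harmonic of degree $\ell$, the operator $-\Delta-cQ$ corresponds to
$$-\partial_\xi^2+(\ell+2)^2-cq.\tag{3.2}$$
The eigenvalues of $-\partial_\xi^2-q$ are $-4,-1$, and those of $-\partial_\xi^2-2q$ are $-9,-4,-1$. Hence $L_I\ge0$, and the kernel of $\mathcal L$ in $L^3+L^{12}$ is spanned by $i\Gamma\mathbf Q$, $\Lambda\mathbf Q$ and the $\partial_j\mathbf Q$.

Variation of constants in (3.2) also gives the following solvability statement.

**(S)** Let $k\in\{1,2,3\}$. If $F=\mathcal O(\langle x\rangle^{-k-2})$ involves finitely many harmonics and is orthogonal to $\ker\mathcal L$, then $\mathcal LG=F$ has a solution $G=\mathcal O(\langle x\rangle^{-k})$ involving the same harmonics.

Eigenvalues $\pm i\omega\ne0$ of $\mathcal H$ correspond to solutions of
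$$L_Rf=\omega Dg,\qquad L_Ig=\omega Df.\tag{3.3}$$
If $(f,g)\in H^2$ is a nonzero complex solution and $\omega\in\mathbb C\setminus\{0\}$, then
$$\omega^2\in\mathbb R.\tag{3.4}$$
Indeed, in the Hermitian product, $\omega(Df,g)=(L_Ig,g)>0$, while $\omega(Dg,f)=(L_Rf,f)$ is real.

**Lemma 3.1** ([1, Lemma 7.1]). *The operator $\mathcal H$ has exactly one positive eigenvalue $e_0$. It is simple, and its eigenfunction $Y$ is a Schwartz function.*

The following proposition is proved in Appendix B.

**Proposition 3.2.** *Let $\mathcal K$ be the set of $\kappa>0$ for which (3.3) has a nonzero, exponentially decaying solution in some harmonic sector, with $\omega>0$. Then $\mathcal K\cap[\frac12,2]=\emptyset$, and $\mathcal K$ has no accumulation point in $(0,\infty)$.*

From now on, $\kappa\notin\mathcal K\cup\{\frac12\}$.

### The frequency of a moving bubble

By (S), there is a real $\Xi_j=\mathcal O(\langle x\rangle^{-3})$, in the sector $\ell=1$, with $L_I\Xi_j=-D\partial_j\mathbf Q$. Set
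$$n=\|Q\|_{L^2}^2,\qquad m=\langle D\Gamma\mathbf Q,\mathbf Q\rangle=(1+\sigma)n,\qquad\mu=-\langle D\partial_1\mathbf Q,\Xi_1\rangle,\qquad\nu=\mu/m .$$

**Lemma 3.3.** *We have $0<\iota<1$. The number $\nu$ lies strictly between $\frac14$ and $\frac\sigma8$, and $\varrho=\max(\frac14,\frac\sigma8)/\nu$.*

*Proof.* We have $(-\Delta-Q)(x_1Q/2)=-\partial_1Q$, so $\int\partial_1Q(-\Delta-Q)^{-1}\partial_1Q=n/4$. On the sector $\ell=1$ we have $-\Delta+2Q>-\Delta-Q>0$, and therefore $0<\iota<1$. Since $(1,\sigma)=\frac{1+\sigma}3(1,2)+\frac{2-\sigma}3(1,-1)$, the splitting (3.1) gives
$$\nu=\frac{1+\sigma}{12}+\iota\,\frac{(2-\sigma)^2}{24(1+\sigma)} .$$
With $\iota$ replaced by $0$ or by $1$, the right side equals $\frac13\cdot\frac14+\frac23\cdot\frac\sigma8$ or $\frac1{1+\sigma}\cdot\frac14+\frac\sigma{1+\sigma}\cdot\frac\sigma8$. Both lie strictly between $\frac14$ and $\frac\sigma8$. Putting $\sigma=1/\kappa$ gives (1.2). ∎

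Consequently, exactly one of the numbers
$$c_j=d_j^2/4-\nu d_j\Gamma_j,\qquad\text{that is,}\qquad c_1=\tfrac14-\nu,\quad c_2=2\sigma(\tfrac\sigma8-\nu),$$
is positive, and the other is negative. We call the positive one $c_*$ and set
$$A=\frac{n\,c_*^2}{64\pi^2(1+\sigma)} .$$

### A causal estimate

For $1\le j\le6$, define
$$\Theta_0=Y,\quad\Theta_1=i\Gamma\mathbf Q,\quad\Theta_2=-\Lambda\mathbf Q,\quad\Theta_{2+j}=-\partial_j\mathbf Q,\quad\Theta_{8+j}=i\Xi_j .$$
Then $\mathcal H\Theta_k=0$ for $1\le k\le8$, and $\mathcal H\Theta_{8+j}=\Theta_{2+j}$.

We have $\langle Y,iD\bar Y\rangle=2e_0^{-1}\langle L_I\operatorname{Im}Y,\operatorname{Im}Y\rangle>0$. Let $Z_0$ be the multiple of $iD\bar Y$ with $\langle Y,Z_0\rangle=1$. It satisfies $\langle\mathcal H\varepsilon,Z_0\rangle=e_0\langle\varepsilon,Z_0\rangle$. Choose $Z_1,\dots,Z_{14}\in C_c^\infty$ so that $\langle\Theta_k,Z_l\rangle=\delta_{kl}$ for $0\le k,l\le14$. For $\varphi=\langle x\rangle^{-2}\varepsilon$, put
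$$\pi_k(\varepsilon)=\langle\mathcal H\varepsilon+\varepsilon,Z_k\rangle,\qquad\mathcal W\varphi=iD^{-1}N'(\mathbf Q)\varepsilon-\sum_{k=0}^{14}\pi_k(\varepsilon)\Theta_k,\qquad \mathsf k(\tau)=\langle x\rangle^{-2}S(\tau)\mathcal W .$$
By (2.1) and Lemma 2.1, $\|\mathsf k(\tau)\|_{\dot H^1\to\dot H^1}\lesssim\langle\tau\rangle^{-5/4}$.

For $\tau>0$, the operator $\langle x\rangle^{-2}S(\tau)\mathcal T\mathcal W$ is compact on $\dot H^1$ and is norm continuous in $(\tau,\mathcal T)$. Indeed, the multipliers $\langle x\rangle^{-2}$ and $\langle x\rangle^2Q$ are norm limits of $C_c^\infty$ multipliers, the kernel of $S(\tau)$ is smooth, and the remaining terms have finite rank.

**Proposition 3.4.** *Let $\mathsf K\varphi(s)=\int_0^\infty\mathsf k(\tau)\varphi(s-\tau)\,d\tau$. There is $C$ such that, for every $s_1$ and every $\varphi\in L^2((-\infty,s_1);\dot H^1)$,*
$$\|\varphi\|_{L^2((-\infty,s_1);\dot H^1)}\le C\|\varphi-\mathsf K\varphi\|_{L^2((-\infty,s_1);\dot H^1)} .$$

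*Proof.* We complexify the real-linear operators. The Laplace transform $\hat{\mathsf k}(z)$ is compact and continuous for $\operatorname{Re}z\ge0$, is analytic for $\operatorname{Re}z>0$, and tends to zero at infinity. By the Fredholm alternative and the Paley–Wiener theorem, it suffices to show that $\varphi=\hat{\mathsf k}(z)\varphi$ implies $\varphi=0$.

Let
$$\varepsilon=\langle x\rangle^2\varphi=\int_0^\infty e^{-z\tau}S(\tau)\mathcal W\varphi\,d\tau\in\dot H^1+\dot W^{1,4}\subset L^3+L^{12}.$$
It solves $z\varepsilon=\mathcal H\varepsilon-\sum\pi_k(\varepsilon)\Theta_k$. Pairing with $Z_k$ gives $(z+1)\langle\varepsilon,Z_k\rangle=0$. Hence $\langle\varepsilon,Z_k\rangle=0$ for all $k$, and $\pi_0(\varepsilon)=0$. It is therefore enough to show that $\varepsilon$ lies in the span of the $\Theta_k$.

*Case $z=0$.* Here $\mathcal L\varepsilon=iD\sum\pi_k\Theta_k$. Pair this with $\chi(x/R)\Theta_l$, $1\le l\le8$. The left side is $O(R^{-6}\int_{r\sim R}|\varepsilon|)$, which tends to zero as $R\to\infty$. Up to antisymmetry, the only nonzero pairings on the right are
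$$\langle iD\Theta_1,\Theta_2\rangle=-m,\qquad\langle iD\Theta_{8+j},\Theta_{2+j}\rangle=-\mu .$$
So $\pi_1=\pi_2=\pi_{8+j}=0$, and $\varepsilon-\sum_j\pi_{2+j}\Theta_{8+j}\in\ker\mathcal L$.

*Case $z\ne0$.* Since $\mathcal H$ is nilpotent on the span of $\Theta_1,\dots,\Theta_{14}$, there is $\Theta$ in this span with $(z-\mathcal H)\Theta=\sum\pi_k\Theta_k$. Then $\varepsilon'=\varepsilon+\Theta$ solves $\mathcal H\varepsilon'=z\varepsilon'$. By Lemma 2.1, $\int_0^\infty e^{-z\tau}S(\tau)(z-iD^{-1}\Delta)\Theta\,d\tau=\Theta$, so
$$\varepsilon'=\int_0^\infty e^{-z\tau}S(\tau)\,iD^{-1}N'(\mathbf Q)\varepsilon'\,d\tau.\tag{3.5}$$
If $\operatorname{Re}z>0$, then (3.5) gives $\varepsilon'\in H^2$. By (3.4) and Lemma 3.1, $\varepsilon'$ is a multiple of $Y$.

If $z=\pm i\omega$ with $\omega>0$, project on a harmonic sector. We obtain a complex solution $(f,g)$ of (3.3), which is $O(r^{-1/2})$ at infinity by the radial Sobolev inequality. After a complex conjugation if necessary, (3.5) says that
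$$f+g=(-\Delta-\omega D-i0)^{-1}F,\qquad f-g=(-\Delta+\omega D)^{-1}G,\qquad F,G=O(r^{-9/2}).$$
The radial Green functions give
$$(f+g)_j=C_jr^{-5/2}e^{i\sqrt{\omega d_j}\,r}+o(r^{-5/2}),\qquad f-g=o(r^{-5/2}),$$
with the corresponding asymptotics for the derivatives.

The system (3.3) is real and symmetric. So its Wronskian $r^5\operatorname{Im}(\bar f\cdot\partial_rf+\bar g\cdot\partial_rg)$, formed with the weights $(1,\frac12)$, is constant. It vanishes at $r=0$, which forces $C_1=C_2=0$.

The equation for $r^{5/2}(f,g)$ is an integrable perturbation, at infinity, of a diagonalizable system with constant coefficients. By Levinson's theorem [3, Chapter 3, §8], a solution which is $o(r^{-5/2})$ decays exponentially. Since $\kappa\notin\mathcal K$, every harmonic of $\varepsilon'$ vanishes. ∎

## 4. Modulation analysis

The profile of a wave with velocity $b$ and frequency $\nu|b|^2$ should solve $\mathcal D_bF=N(F)$, where
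$$\mathcal D_b=-\Delta+\nu|b|^2D\Gamma+iD\,b\cdot\nabla .$$

**Lemma 4.1.** *For small $b\neq0$ there is $Q_b$, supported in $\{r\le2/|b|\}$ and smooth in $(b,x)$, such that, uniformly in $b$,*
$$Q_b=\mathcal O(\langle x\rangle^{-4}),\qquad Q_b-\mathbf Q=|b|\,\mathcal O(\langle x\rangle^{-3}),\qquad\partial_{b_j}Q_b=\mathcal O(\langle x\rangle^{-3}),\qquad\partial_{b_j}Q_b-i\Xi_j=|b|\,\mathcal O(\langle x\rangle^{-2}).$$
*The error $\Psi_b=\mathcal D_bQ_b-N(Q_b)$ satisfies*
$$\Psi_b,\ |b|\partial_b\Psi_b=|b|^4\,\mathcal O(\langle x\rangle^{-2}).\tag{4.1}$$
*Moreover $M(Q_b)=\frac m2+O(|b|)$ and $P(Q_b)=\mu b+O(|b|^2)$.*

*Proof.* We take
$$Q_b=\chi(|b|x)\big(\mathbf Q+Q^{(1)}+Q^{(2)}+Q^{(3)}\big),$$
where $Q^{(k)}=|b|^k\mathcal O(\langle x\rangle^{k-4})$ is a homogeneous polynomial of degree $k$ in $b$. We solve $\mathcal D_bF=N(F)$ order by order. At first order, $Q^{(1)}=i\,b\cdot\Xi$.

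At second order, for $b=(1,0,\dots,0)$, the equation is
$$L_RQ^{(2)}=D\partial_1\Xi_1+N(i\Xi_1)-\nu D\Gamma\mathbf Q .$$
The right side involves only $\ell=0,2$. To apply (S), we must check that it is orthogonal to $\Lambda\mathbf Q$.

Integration by parts gives $\langle L_I\Xi_1,\Lambda\Xi_1\rangle=\langle N(i\Xi_1),\Lambda\mathbf Q\rangle$. On the other hand, using $\Lambda^*=-\Lambda-2$ and $\Lambda\partial_1=\partial_1\Lambda-\partial_1$,
$$\langle L_I\Xi_1,\Lambda\Xi_1\rangle=-\langle D\partial_1\mathbf Q,\Lambda\Xi_1\rangle=-\langle D\partial_1\Xi_1,\Lambda\mathbf Q\rangle-\mu .$$
Since $\langle D\Gamma\mathbf Q,\Lambda\mathbf Q\rangle=-m$, the required pairing equals $-\mu+\nu m=0$.

At third order, the source is imaginary, is $\mathcal O(\langle x\rangle^{-3})$, and involves only $\ell=1,3$. The operator $L_I$ has no kernel in these sectors, so (S) applies.

The terms of order at least four are $|b|^4\mathcal O(\langle x\rangle^{-2})$ for $r\le2/|b|$. The terms produced by the cutoff have size $|b|^6$ and are supported where $r\sim1/|b|$. This proves (4.1). The other assertions follow from the expansion. ∎

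Let $U$ be a solution. We write
$$U(t)=\mathcal T(t)Q_{b(t)}+\varepsilon(t),\qquad\tilde\varepsilon=\mathcal T^{-1}\varepsilon,\qquad\varphi=\langle x\rangle^{-2}\tilde\varepsilon,\qquad a=\langle\tilde\varepsilon,Z_0\rangle,$$
where $\mathcal T(t)=\mathcal T_{\theta(t),\lambda(t),X(t)}$, and we abbreviate $\|\varphi\|=\|\varphi\|_{1,2}$. We impose
$$\langle\tilde\varepsilon,Z_k\rangle=0,\qquad1\le k\le14 .$$
As long as $\|\varphi\|$ and $b\ne0$ are small, the implicit function theorem provides such parameters $(\theta,\lambda,X,b)$. They are $C^1$ in $t$ and depend continuously on the data.

Let $ds=dt/\lambda^2$, and put
$$\gamma=\big(\theta_s-\nu|b|^2,\ \lambda_s/\lambda,\ X_s/\lambda-b,\ b_s\big),\qquad(\Theta_k^b)_{k=0}^{14}=\big(Y,\ i\Gamma Q_b,\ -\Lambda Q_b,\ -\nabla Q_b,\ \partial_bQ_b\big).$$
Since $N$ is quadratic, (1.1) becomes
$$\partial_t\varepsilon=iD^{-1}\Delta\varepsilon+iD^{-1}N(\varepsilon)+\lambda^{-2}\mathcal T\big(\Phi-iD^{-1}\Psi_b\big),\qquad\Phi=iD^{-1}N'(Q_b)\tilde\varepsilon-\sum_{k=1}^{14}\gamma_k\Theta_k^b.\tag{4.2}$$

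**Lemma 4.2.** *We have $\gamma_k=\pi_k(\tilde\varepsilon)+r_k$ for $1\le k\le14$, and $a_s=e_0a+r_0$, where*
$$\sum_{k=0}^{14}|r_k|\lesssim(|b|+\|\varphi\|)\|\varphi\|+|b|^4 .$$
*In particular $|\gamma|\lesssim\|\varphi\|+|b|^4$.*

*Proof.* The equation for $\tilde\varepsilon$ is
$$\tilde\varepsilon_s=iD^{-1}\big(\Delta\tilde\varepsilon+N(\tilde\varepsilon)-\Psi_b\big)+\Phi-\Big(i\theta_s\Gamma-\frac{\lambda_s}\lambda\Lambda-\frac{X_s}\lambda\cdot\nabla\Big)\tilde\varepsilon .$$
Pair it with $Z_0,\dots,Z_{14}$, and use Lemma 4.1 and $\langle\Theta_k^b,Z_l\rangle=\delta_{kl}+O(|b|)$. ∎

Define $\mathcal W_b$ as $\mathcal W$, with $\mathbf Q$ and $\Theta_k$ replaced by $Q_b$ and $\Theta_k^b$ but with the same $\pi_k$. Then $\mathcal W_b\to\mathcal W$ in operator norm on $\dot H^1$ as $b\to0$, and
$$\Phi=\mathcal W_b\varphi+(1+e_0)\,a\,Y-\sum_{k=1}^{14}r_k\Theta_k^b.\tag{4.3}$$

## 5. Decay of the remainder

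A solution of (1.3) is given by
$$\lambda_*(t)=t^{-\beta},\qquad b_*(t)=(2\beta/A)^{1/4}\,t^{-\zeta},\qquad\zeta=\frac{1+2\beta}4\in\Big(\frac14,\frac12\Big).$$
Note that $\lambda_*^2\sim t\,b_*^4$. Fix exponents
$$\zeta<\alpha<\min\big(\tfrac12,\tfrac32\zeta\big),\qquad\eta=\tfrac12(\alpha-\zeta).$$
We consider a solution on $[t_0,t_1]$ such that
$$\|U(t_0)\|_{L^2}\lesssim1,\qquad\|\varepsilon(t_0)\|_{1,2}+\|\varepsilon(t_0)\|_{1,3/2}\lesssim t_0^{-\alpha}.\tag{5.1}$$
For a fixed unit vector $\hat b$ and a constant $K$, we make the bootstrap assumptions
$$|\lambda/\lambda_*-1|\le\tfrac12,\qquad|b/b_*-\hat b|\le\tfrac12,\tag{5.2}$$
$$\|\nabla\varepsilon\|_{L^2L^3(I_T)}\le T^{-1/4}\quad(T\ge t_0),\qquad\|t^\alpha\varphi\|_{L^2_s\dot H^1}+\sup_t t^\alpha\|\varphi\|\le K,\tag{5.3}$$
$$|a|\le t^{-\alpha}.\tag{5.4}$$
Implicit constants do not depend on $K,t_0,t_1$. The symbol $o(1)$ refers to $t_0\to\infty$ with $K$ fixed.

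By Duhamel's formula for (4.2),
$$\varepsilon=\varepsilon^0+\varepsilon^N+\varepsilon^\Phi+\varepsilon^\Psi,$$
where $\varepsilon^0=S(t-t_0)\varepsilon(t_0)$ and the other terms are generated by $N(\varepsilon)$, $\Phi$ and $\Psi_b$. The term $\varepsilon^\Psi$ is the Cherenkov radiation.

**Proposition 5.1.** *If $K$ is large and then $t_0$ is large, (5.3) holds with its right sides halved. Moreover, $\sup_t\|\varepsilon\|_{1,2}\lesssim t_0^{-\zeta}$, and*
$$\|\mathcal T^{-1}\varepsilon^\Psi\|_{1,4}\lesssim|b|^{7/2},\qquad[\varepsilon-\varepsilon^\Psi]_T\lesssim T^{-\zeta-\eta}.\tag{5.5}$$

*Proof.* Primes on $\lambda,b,\mathcal T$ denote values at a time $t'$, or at the corresponding $s'$.

**Step 1. Global norms.** Lemma 2.2 and (5.1) give $[\varepsilon^0]_T\lesssim t_0^{1/2-\alpha}T^{-1/2}$.

By conservation of mass, $\|\varepsilon\|_{L^2}\lesssim1$. Hence
$$\|N(\varepsilon)\|_{1,2}\lesssim\|\varepsilon\|_{1,3}^2,\qquad\|N(\varepsilon)\|_{1,3/2}\lesssim\|\varepsilon\|_{L^3}\|\varepsilon\|_{1,3}\lesssim\|\varepsilon\|_{1,3}^{3/2}.$$
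By (5.3), the integrals of these quantities over $I_T$ are $O(T^{-1/2})$ and $O(T^{-1/8})$. Therefore $[\varepsilon^N]_T\lesssim T^{-1/2}$.

For the other two sources, note that $\|\lambda^{-2}\mathcal TF\|_{L^2_t\dot W^{1,3/2}}=\|F\|_{L^2_s\dot W^{1,3/2}}$, and that $I_T$ has $s$-length $O(b_*(T)^{-4})$. By Lemma 4.1 and (2.1),
$$\|\Psi_b\|_{1,3/2}\lesssim|b|^3,\qquad\|\Phi\|_{1,3/2}\lesssim\big|\log|b|\big|\,(\|\varphi\|+|b|^4).$$
The corresponding $L^2_s$ norms on $I_T$ are $O(T^{-\zeta})$ and $O(KT^{-\alpha}\log T)$. So Lemma 2.2 gives $[\varepsilon^\Psi]_T\lesssim T^{-\zeta}$ and $[\varepsilon^\Phi]_T\lesssim T^{-\zeta-\eta}$.

This proves the second bound in (5.5). Since $\zeta>\frac14$, it also improves the first bound in (5.3). Summing the source norms over dyadic $T$ and using the Strichartz estimate gives $\|\varepsilon\|_{1,2}\lesssim t_0^{-\zeta}$.

**Step 2. The radiation term.** By (4.1), Lemma 2.1 and the bound $\|\Psi_b\|_{1,4/3}\lesssim|b|^{5/2}$,
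$$\|S(\tau)\Psi_b\|_{1,4}\lesssim\min\big(|b|^4\tau^{-3/4},\ |b|^{5/2}\tau^{-3/2}\big).\tag{5.6}$$
For $t'\in[t/2,t]$, we have $\lambda'\sim\lambda$ and $|b'|\sim|b|$. Integrating (5.6) in $\tau$, we see that these times contribute $O(|b|^{7/2})$ to $\|\mathcal T^{-1}\varepsilon^\Psi\|_{1,4}$. The times $t'<t/2$ contribute at most a constant times
$$\int_{t_0}^{t/2}\Big(\frac{\lambda\lambda'}t\Big)^{3/2}|b'|^{5/2}\frac{dt'}{\lambda'^2}\lesssim|b|^{5/2}\Big(\frac{\lambda^2}t\Big)^{1/2}\lesssim|b|^{9/2}.\tag{5.7}$$
Here we used $\lambda'^{-1/2}|b'|^{5/2}\sim t'^{-1/4-3\zeta/2}$ and $\zeta<\frac12$. This proves (5.5).

**Step 3. The local norm.** Let $\psi=t^\alpha\varphi$, extended by zero before the initial time. By (4.3),
$$\psi(s)=\int_{s'<s}\mathsf k_*(s,s')\psi(s')\,ds'+h(s),\qquad\mathsf k_*(s,s')=\Big(\frac t{t'}\Big)^\alpha\langle x\rangle^{-2}\mathcal T^{-1}S(t-t')\mathcal T'\mathcal W_{b'},$$
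where $h$ collects all other terms. By (2.1) and Lemma 2.1,
$$\|\mathsf k_*(s,s')\|\lesssim\begin{cases}\langle s-s'\rangle^{-5/4},&t'\ge t/2,\\ (t/t')^\alpha\,\lambda^{3/2}\lambda'\,t^{-5/4},&t'<t/2.\end{cases}\tag{5.8}$$
Since $2\alpha<1$, the second part satisfies
$$\int\|\mathsf k_*\|^2ds'\lesssim\lambda^3t^{-3/2},\qquad\iint\|\mathsf k_*\|^2\,ds'\,ds=o(1).$$

By Lemma 4.2, $|\theta_s|+|\lambda_s/\lambda|+|X_s/\lambda|=o(1)$. Hence, for each fixed $\tau>0$, we have $\mathsf k_*(s,s-\tau)\to\mathsf k(\tau)$ in norm, uniformly in $s$, as $t_0\to\infty$. Here we use the norm continuity noted before Proposition 3.4. By (5.8), dominated convergence and Young's inequality, the operator with kernel $\mathsf k_*$ differs from $\mathsf K$ by $o(1)$ on $L^2_s\dot H^1$.

Proposition 3.4 now gives $\|\psi\|_{L^2_s}\lesssim\|h\|_{L^2_s}$. Then (5.8) and the Cauchy–Schwarz inequality give
$$\|\psi\|_{L^2_s\cap L^\infty_s}\lesssim\|h\|_{L^2_s\cap L^\infty_s}.$$
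It remains to bound the three kinds of terms in $h$.

- By (2.1), the norm of $\langle x\rangle^{-2}\mathcal T^{-1}V$ in $(L^2_s\cap L^\infty_s)\dot H^1$ on $I_T$ is $O([V]_T)$. Since $\alpha<\frac12$, Step 1 shows that $\varepsilon^0$ and $\varepsilon^N$ contribute $O(1)$.
- By (5.5), $\varepsilon^\Psi$ contributes $O(T^{\alpha-3\zeta/2})$ on $I_T$. These bounds sum to $o(1)$.
- The last two terms of (4.3) enter through kernels obeying (5.8). Lemma 4.2 and (5.3) give $\|t^\alpha r_k\|_{L^2_s}=o(1)$. Integrating $a_s=e_0a+r_0$ backward from $t_1$ and using (5.4), we get $\|t^\alpha a\|_{L^2_s}\lesssim1$.

Thus $\|\psi\|_{L^2_s\cap L^\infty_s}\le C$ with $C$ independent of $K$. We take $K\geq 4C$. ∎

## 6. The radiation law

We fix $K$ and keep the assumptions of Section 5. Put $\eta'=\eta/8$.

**Proposition 6.1.** *For $T\ge t_0$ and $t\in I_T$,*
$$\lambda^2(t)-\lambda^2(T)=-A\int_T^t|b|^4\,dt'+O(\lambda^2T^{-\eta'}),$$
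$$(\lambda b)(t)-(\lambda b)(T)=-\varrho A\int_T^t|b|^4\frac b\lambda\,dt'+O(\lambda|b|T^{-\eta'}).$$

*Proof.* Choose a radius $R\sim\lambda_*(T)/b_*(T)$ such that $R\ge4\lambda/|b|$ on $I_T$. Then $\mathcal TQ_b$ is supported in $\{|x-X|\le R/2\}$, so $U=\varepsilon$ on the annulus $\Omega=\{R\le|x-X|\le2R\}$. Let $B=\{|x-X|\le2R\}$, and put
$$\|F\|_B=\|\nabla F\|_{L^2(B)}+\|F\|_{L^3(B)} .$$
Define $\|F\|_\Omega$ in the same way. Since $R\lesssim T^{1/2}$, the bounds (5.5) and Hölder's inequality give, on $I_T$,
$$\|\varepsilon^\Psi\|_B\lesssim|b|^2,\qquad\|\varepsilon-\varepsilon^\Psi\|_B\lesssim|b|T^{-\eta},\qquad\int_{I_T}\|\varepsilon-\varepsilon^\Psi\|_B^2\,dt\lesssim R^2T^{-2\zeta-2\eta}\lesssim\lambda^2T^{-2\eta}.\tag{6.1}$$
By Lemma 4.2 and (5.3), we also have
$$\|\gamma\|_{L^2_s\cap L^\infty_s}\lesssim|b|T^{-\eta}\qquad\text{on }[T/2,2T].\tag{6.2}$$

**Step 1. The parameters vary slowly.** Let $M_R=\int\chi_R\mathfrak m$ and $P_R=\int\chi_R\mathfrak p$. We have $\|\mathcal TQ_b\|_{L^2}\lesssim\lambda$ and $\|\varepsilon\|_{L^2(B)}\lesssim R\|\varepsilon\|_B\lesssim\lambda T^{-\eta}$. So Lemma 4.1 gives
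$$M_R=\tfrac m2\lambda^2+O(\lambda^2T^{-\eta}),\qquad P_R=\mu\lambda b+O(\lambda|b|T^{-\eta}).\tag{6.3}$$
By (6.2), $|dX/dt|\lesssim1/R$. Hence (2.2) and (2.3) give
$$\Big|\frac{dM_R}{dt}\Big|+R\Big|\frac{dP_R}{dt}\Big|\lesssim\|\varepsilon\|_\Omega^2 .$$
Integrate, and use (6.1), (6.3) and $\lambda^2\sim T|b|^4$. Applying the result on two adjacent intervals, we find
$$\frac{|\lambda-\lambda'|}\lambda+\frac{|b-b'|}{|b|}\lesssim\frac{t-t'}T+T^{-\eta}\qquad\text{for }t\in I_T,\ t'\in[t/2,t].\tag{6.4}$$

**Step 2. The field on the annulus.** Fix $t\in I_T$ and write $t'=t-\lambda^2\tau$. Then
$$\mathcal T^{-1}\varepsilon^\Psi(t)=-\int_0^{(t-t_0)/\lambda^2}S(\tau)\,iD^{-1}\Psi^\tau\,d\tau,\qquad\Psi^\tau=(\lambda/\lambda')^2\,\mathcal T^{-1}\mathcal T'\Psi_{b'} .$$
We compare $\Psi^\tau$ with the source produced by uniform motion,
$$\Psi_\infty^\tau=e^{-i\nu|b|^2\tau\Gamma}\Psi_b(\cdot+\tau b).$$
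Put $\upsilon=|b|^2\tau$ and $\delta=T^{-\eta}+\upsilon|b|^2$, and let $t'\ge t/2$. The right side of (6.4) is $O(\delta)$. Integrating the definition of $\gamma$, and using (6.2) with the Cauchy–Schwarz inequality, we obtain
$$\big|\theta(t)-\theta(t')-\nu\upsilon\big|+|b|\,\Big|\frac{X(t)-X(t')}\lambda-\tau b\Big|\lesssim(1+\upsilon)\delta .$$
By (4.1), each of the functions $\Psi_b$, $|b|^{-1}\nabla\Psi_b$, $\Lambda\Psi_b$ and $|b|\partial_b\Psi_b$ has $\dot W^{1,4/3}$ norm $O(|b|^{5/2})$. Hence
$$\|\Psi^\tau-\Psi^\tau_\infty\|_{1,4/3}\lesssim|b|^{5/2}(1+\upsilon)\delta .$$

Let $L=T^{\eta/2}$, and suppose that $t-t_0\ge L\lambda^2/|b|^2$. This excludes only a part of $I_T$ of length $O(T^{1-\eta})$. For $1/L\le\upsilon\le L$, we use the last estimate and the dispersive estimate. For the other values of $\upsilon$, we use (5.6) and (5.7). Since $L^{3/2}T^{-\eta}+L^{-1/4}+|b|\lesssim T^{-\eta'}$, we obtain
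$$\Big\|\mathcal T^{-1}\varepsilon^\Psi+\int_0^\infty S(\tau)\,iD^{-1}\Psi_\infty^\tau\,d\tau\Big\|_{1,4}\lesssim|b|^{7/2}T^{-\eta'}.$$
The integral here equals
$$\int_0^\infty e^{-i\tau D^{-1}\mathcal D_b}\,iD^{-1}\Psi_b\,d\tau=(\mathcal D_b-i0)^{-1}\Psi_b=Q_b-(\mathcal D_b-i0)^{-1}N(Q_b).$$

On the $j$-th component, $\mathcal D_b=-(\nabla-\frac i2d_jb)^2-c_j|b|^2$. So the kernel of $(\mathcal D_b-i0)^{-1}$ is
$$G_{b,j}(x)=e^{id_jb\cdot x/2}\,|b|^4\,\mathfrak g_j(|b|r),$$
where $\mathfrak g_j$ is the outgoing fundamental solution of $-\Delta-c_j$ in $\mathbb R^6$. The function $N(Q_b)$ is supported in $\{r\le2/|b|\}$, and
$$\int N(Q_b)=n(1,1)+O(|b|),\qquad\int r|N(Q_b)|\lesssim1 .$$
Since $\mathfrak g_j$ is smooth away from the origin, we conclude that
$$\|\varepsilon^\Psi-V\|_\Omega\lesssim|b|^2T^{-\eta'},\qquad V=n\,\mathcal T(G_{b,1},G_{b,2}).\tag{6.5}$$

**Step 3. The fluxes.** In (2.2) and (2.3), replace $U$ by $V$ and $dX/dt$ by $b/\lambda$, and drop the cubic term. By (6.1), (6.2) and (6.5), this changes the time integrals over any subinterval of $I_T$ by $O(\lambda^2T^{-\eta'})$ and $O(\lambda|b|T^{-\eta'})$ respectively. The times excluded in Step 2 contribute no more than this, by (6.1).

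To compute the resulting fluxes, we may assume by symmetry that $\mathcal T$ is the identity. Write $V_j=e^{id_jb\cdot x/2}h_j(r)$ and $\mathbf j_j=\operatorname{Im}(\bar h_j\nabla h_j)$. The mass flux (2.2) becomes
$$\sum_j\int\nabla\chi_R\cdot\mathbf j_j .$$
In (2.3), the terms containing $\operatorname{Re}(\partial_k\bar h_j\partial_lh_j)$ or $\partial_k\Delta\chi_R$ vanish by parity. What remains is
$$\sum_j\frac{d_j}{2\Gamma_j}\,b\int\nabla\chi_R\cdot\mathbf j_j .$$

If $c_j<0$, then $\mathfrak g_j$ is real and $\mathbf j_j=0$. If $c_j=c_*$, then
$$\mathfrak g_j(r)=\frac i4\,\frac{c_*}{(2\pi r)^2}\,H_2^{(1)}(\sqrt{c_*}\,r).$$
By the Wronskian of the Hankel functions, the flux of $\operatorname{Im}(\bar{\mathfrak g}_j\nabla\mathfrak g_j)$ through every sphere is $c_*^2/(128\pi^2)$. For this index $j$, Lemma 3.3 gives $d_j/(2\Gamma_j)=2\varrho\nu$. Restoring the scale, the two fluxes are
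$$-\frac{n^2c_*^2}{128\pi^2}|b|^4=-\frac m2A|b|^4\qquad\text{and}\qquad-\frac m2A|b|^4\cdot\frac{2\varrho\nu\, b}\lambda=-\mu\varrho A|b|^4\frac b\lambda .$$
Together with (6.3), this proves the proposition. ∎

## 7. Proof of the main result

*Proof of Theorem 1.2.* Define $t_0$ by $b_*(t_0)=|b_0|$, so that $t_0\to\infty$ as $b_0\to0$. Put $\hat b=b_0/|b_0|$. After a rescaling and a time translation, we consider the data
$$U(t_0)=\mathcal T_{0,\lambda_*(t_0),0}\,(Q_{b_0}+w+a_0Y),\qquad|a_0|\le2t_0^{-\alpha}.$$
Since $\langle Y,Z_k\rangle=0$ for $k\ge1$, the modulation parameters at $t_0$ differ from $(0,\lambda_*(t_0),0,b_0)$ by $O(|b_0|^2)$ in rescaled units. Also $|b_0|^2\big|\log|b_0|\big|=o(t_0^{-\alpha})$. Hence (5.1) holds, (5.2) and (5.3) hold strictly near $t_0$, and $a(t_0)=a_0+o(t_0^{-\alpha})$.

**Step 1. Improvement of (5.2).** Suppose that (5.2)–(5.4) hold on $[t_0,t_1]$. Put
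$$J=\lambda^{1-2\varrho}\,b,\qquad z=\lambda^2/|b|^4 .$$
Along exact solutions of (1.3), $J$ is constant and $dz/dt=(4\varrho-3)A=A/(2\beta)$.

On $I_T$, normalize $\lambda$ and $b$ by $\lambda_*(T)$ and $b_*(T)$, and normalize time by $T$. Then (1.3) is a smooth system on a compact set independent of $T$. So Proposition 6.1 and Gronwall's inequality give
$$J(t)=J(T)+O(T^{-\eta'}),\qquad z(t)=z(T)+\frac A{2\beta}(t-T)+O(T^{1-\eta'}).$$
Summing over dyadic intervals,
$$J(t)=J(t_0)+O(t_0^{-\eta'}),\qquad z(t)=\frac{At}{2\beta}\big(1+O(t^{-\eta'})\big).\tag{7.1}$$
Since $\lambda=(z|J|^4)^{-\beta}$ and $b=J\lambda^{2\varrho-1}$, we obtain $\lambda/\lambda_*=1+o(1)$ and $b/b_*=\hat b+o(1)$. This improves (5.2).

**Step 2. Choice of $a_0$.** By Proposition 5.1, the $L^4_{t,x}$ norm of $U$ is finite on any bounded interval on which (5.2)–(5.4) hold. So $U$ continues beyond such an interval. By Proposition 5.1 and Step 1, the bootstrap can end only at a time when $|a|=t^{-\alpha}$. At that time, Lemma 4.2 gives
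$$\frac d{ds}\big(t^{2\alpha}a^2\big)=2e_0+o(1)>0 .$$
If $|a(t_0)|\ge t_0^{-\alpha}$, we take $t_0$ to be the exit time.

Suppose that the exit time were finite for every $a_0$. By transversality, the sign of $a$ at the exit time would be a continuous function of $a_0$. But this sign is $\pm1$ at $a_0=\pm2t_0^{-\alpha}$, which is impossible. So for some $a_0$, (5.2)–(5.4) hold for all $t\ge t_0$. Assertion 1 follows from Proposition 5.1.

**Step 3. Asymptotics.** The increments of $J$ over dyadic intervals are summable, so $J(t)\to J_\infty\ne0$. By (7.1), $t^\beta\lambda(t)$ and $t^\zeta b(t)$ have nonzero limits. Moreover $dX/dt=(b+O(t^{-\alpha}))/\lambda$, and $1-\zeta+\beta=(3+2\beta)/4$. This proves assertion 3.

By Step 1 of the proof of Proposition 5.1, the source terms in (4.2) belong to $L^1\dot H^1+L^2\dot W^{1,3/2}$ on $[t_0,\infty)$. They also belong to $L^2_tL^{3/2}_x$. Indeed, $\|\lambda^{-2}\mathcal TF\|_{L^{3/2}}=\|F\|_{L^{3/2}}$, and
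$$\|N(\varepsilon)\|_{L^{3/2}}\lesssim\|\varepsilon\|_{L^2}\|\varepsilon\|_{1,3},\qquad\|\Psi_b\|_{L^{3/2}}\lesssim|b|^2,\qquad\|\Phi\|_{L^{3/2}}\lesssim|b|^{-1}\|\varphi\|+|b|^3 .$$
These are square integrable in $t$, by (5.3) and the inequalities $4\zeta>1$ and $\lambda/|b|\lesssim t^\alpha$.

By the Strichartz estimates, $S(-t)\varepsilon(t)$ converges in $H^1$. Since $\mathcal T(Q_b-\mathbf Q)\to0$ in $H^1$, assertion 2 follows. Undoing the rescaling and the time translation completes the proof. ∎

*Proof of Corollary 1.3.* Take $w=0$ and $b_0$ small. The data are Schwartz and close to $\mathbf Q$ in $H^1$. Since $\|\mathcal T\mathbf Q\|_{\dot H^s}=\lambda^{1-s}\|\mathbf Q\|_{\dot H^s}$, the solution scatters in $\dot H^s$ for $0\le s<1$. In particular $M(U_+)=M(U)>0$.

Since $\|S(t)U_+\|_{L^3}\to0$, we have
$$E(U)=E(\mathbf Q)+\tfrac12H(U_+)>E(\mathbf Q),\qquad\mathcal T^{-1}U\to\mathbf Q\ \text{ in }L^3 .$$
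This convergence excludes scattering in $\dot H^1$. Testing it against a fixed Schwartz function with Fourier support away from the origin gives $\|U\|_{\dot H^s}\gtrsim\lambda^{1-s}$. ∎

## Appendix A. Coercivity

In the appendices, $\langle\cdot,\cdot\rangle$ applied to real scalar functions is the usual $L^2$ product, and $\|\cdot\|$ is the $L^2$ norm. Define the operator $\mathcal M$ and its adjoint by
$$\mathcal M=\tfrac72Q\Lambda+\tfrac12(\Lambda Q)-Q,\qquad\mathcal M^*=-\tfrac72Q\Lambda-3(\Lambda Q)-Q .$$

**Lemma A.1.** *Let $\phi\ne0$ be real, radial, smooth and rapidly decaying. Put $G=(-\Delta+2Q)\phi$ and $F=(-\Delta+Q)\phi$. Then*
$$\mathcal P_I(\phi):=\tfrac32\|G\|^2-\big\langle G,\,6Q\Lambda\phi+3(\Lambda Q)\phi-\mathcal M\phi\big\rangle-\tfrac1{12}\|\mathcal M\phi\|^2>0,$$
$$\mathcal P_R(\phi):=3\|F\|^2-\big\langle F,\,9Q\Lambda\phi+9(\Lambda Q)\phi+2\mathcal M^*\phi\big\rangle-\tfrac16\|\mathcal M^*\phi\|^2>0 .$$

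*Proof.* Write $\phi=r^{-1}h(\xi)$, and let primes denote $\partial_\xi$. Then
$$(-\Delta+cQ)\phi=r^{-3}\mathcal A_ch,\qquad\mathcal A_c=-\partial_\xi^2-2\partial_\xi+3+cq,$$
$$Q\Lambda\phi=r^{-3}q(h'+h),\qquad(\Lambda Q)\phi=r^{-3}q'h .$$
Up to a constant factor, the norms become those of $L^2(d\xi)$. Using $q''=4q-q^2$ and $q'^2=4q^2-\frac23q^3$, integration by parts gives
$$\begin{aligned}\int(\mathcal A_ch)^2&=\int h''^2+(10+2cq)h'^2+\big(9+2cq+2cq'+(c+c^2)q^2\big)h^2,\\
\int\mathcal A_ch\cdot qh'&=\int\big(\tfrac12q'-2q\big)h'^2-\big(\tfrac32q'+cqq'\big)h^2,\\
\int\mathcal A_ch\cdot qh&=\int qh'^2+\big(q+q'+(c+\tfrac12)q^2\big)h^2,\\
\int\mathcal A_ch\cdot q'h&=\int q'h'^2+\big(4q-q^2+q'+(c+1)qq'\big)h^2 .\end{aligned}\tag{A.1}$$
In these variables,
$$\mathcal P_I=\int\tfrac32(\mathcal A_2h)^2-\mathcal A_2h\,\big(\tfrac52qh'+(\tfrac72q+\tfrac52q')h\big)-\tfrac1{12}\big(\tfrac72qh'+(\tfrac52q+\tfrac12q')h\big)^2,$$
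$$\mathcal P_R=\int3(\mathcal A_1h)^2-\mathcal A_1h\,(2qh'+3q'h)-\tfrac16\big(\tfrac72qh'+(\tfrac92q+3q')h\big)^2 .$$
Hence $\mathcal P_I=\int\frac32h''^2+a_Ih'^2+b_Ih^2$ and $\mathcal P_R=\int3h''^2+a_Rh'^2+b_Rh^2$, where
$$a_I=15+\tfrac{15}2q-\tfrac{49}{48}q^2-\tfrac{15}4q',\qquad b_I=\tfrac{27}2-\tfrac{15}2q+\tfrac{53}{16}q^2-\tfrac{11}{48}q^3+\tfrac54(3-q)q',$$
$$a_R=30+10q-\tfrac{49}{24}q^2-4q',\qquad b_R=27-6q+\tfrac{109}8q^2-\tfrac{23}{12}q^3+\big(6-\tfrac{13}4q\big)q' .$$

We have $0<q\le6$. Since $|\tanh\xi|\le\frac14+\tanh^2\xi$, we also have $|q'|\le\frac52q-\frac13q^2$. Therefore
$$a_I\ge15-\tfrac{15}8q>0,\qquad a_R\ge30-\tfrac{17}{24}q^2>0 .$$
For $q\le3$,
$$b_I\ge\tfrac{27}2-\tfrac{135}8q+\tfrac{123}{16}q^2-\tfrac{31}{48}q^3\ge\tfrac{27}2-\tfrac{135}8q+\tfrac{23}4q^2>0 .$$
For $q\ge3$,
$$b_I\ge\tfrac{27}2+\tfrac q{16}(30-17q+3q^2)>0 .$$
Finally, $b_R$ is at least the smaller of
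$$27-21q+\tfrac{95}4q^2-3q^3\ge27-21q+\tfrac{23}4q^2>0\qquad\text{and}\qquad27+9q+\tfrac72q^2-\tfrac56q^3\ge27 .$$
All four coefficients are positive, which proves the lemma. ∎

## Appendix B. Spectrum of the linearized operator

*Proof of Proposition 3.2.* Let $(f,g)$ be a real, exponentially decaying solution of (3.3) in the sector $\ell$, with $\omega>0$. Put $F=L_Rf$ and $G=L_Ig$. We split $F$ as we split $f$ in (3.1), and $G$ as we split $g$.

**Step 1. The sectors $\ell\ge1$, for every $\kappa$.** Let $y=r^2/24=e^{2\xi}$. Integration by parts gives
$$\big\langle Dg,(1+y)\Lambda f+(1+3y)f\big\rangle+\big\langle Df,(1+y)\Lambda g+(1+y)g\big\rangle=0 .$$
Multiply by $\omega$, use (3.3), and pass to the variables of (3.2). Identifying each component with its profile, we obtain
$$\tfrac32\mathcal R_2(f_+)+3\mathcal R_{-1}(f_-)+3\mathcal I_1(g_+)+\tfrac32\mathcal I_{-2}(g_-)=0,$$
where
$$\mathcal R_c(\phi)=\int(1+4y)\phi'^2+\big((\ell+2)^2(1+2y)-6y-3cyq\big)\phi^2\,d\xi,$$
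$$\mathcal I_c(\phi)=\int(1+2y)\phi'^2+\big((\ell+2)^2-2y-cyq\big)\phi^2\,d\xi .$$
For $\ell=1$, substitution shows that the Euler–Lagrange equations of $\mathcal R_2$ and $\mathcal I_1$ have the positive solutions
$$\phi_R=y^{3/2}(1+y)^{-3},\qquad\phi_I=y^{3/2}(1+y)^{-2}.$$
Thus, for $\ell=1$,
$$\mathcal R_2(\phi)=\int(1+4y)\phi_R^2\,|(\phi/\phi_R)'|^2,\qquad\mathcal I_1(\phi)=\int(1+2y)\phi_I^2\,|(\phi/\phi_I)'|^2 .$$
These are positive on nonzero functions that decay exponentially in $r$. The forms increase when $\ell$ increases or $c$ decreases. Hence $f=g=0$.

**Step 2. An identity for radial solutions.** Test the $j$-th equations of (3.3) against $\Lambda g_j$ and $\Lambda f_j$, and add. Since $\langle\Lambda\phi,\phi\rangle=-\|\phi\|^2$ and $\langle\Delta\phi,\Lambda\psi\rangle+\langle\Delta\psi,\Lambda\phi\rangle=0$, we get
$$\begin{aligned}\omega\big(\|f_1\|^2+\|g_1\|^2\big)&=\int Q(f_1+f_2)\Lambda g_1+Q(g_2-g_1)\Lambda f_1,\\ \sigma\omega\big(\|f_2\|^2+\|g_2\|^2\big)&=2\int Q(f_1\Lambda g_2+g_1\Lambda f_2).\end{aligned}\tag{B.1}$$
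Let $J_\pm\phi=Q\Lambda\phi\pm(\Lambda Q)\phi$, so that $\int Q\phi\Lambda\psi=-\int\psi J_+\phi$. Insert $f_1-f_2=3f_-$ and $2g_1-g_2=3g_-$ in (B.1). Multiply the $j$-th line by $\omega d_j$ and use (3.3). This gives
$$\|F_1\|^2+\|G_1\|^2=\langle G_1,J_-g_1+3J_+g_-\rangle+3\langle F_1,J_+f_-\rangle,$$
$$\|F_2\|^2+\|G_2\|^2=\langle G_2,J_-g_2-3J_+g_-\rangle-6\langle F_2,J_+f_-\rangle .$$
Add the first identity to half of the second. In the result, the term involving $g_+$ is $3\langle G_+,J_-g_+\rangle$.

This term has a sign. Put $\mathfrak j=Q^2\partial_r(g_+/Q)$. Then $J_-g_+=r\mathfrak j$ and $G_+=-Q^{-1}r^{-5}\partial_r(r^5\mathfrak j)$. Hence
$$\langle G_+,J_-g_+\rangle=-\int\Big(2+\frac{r\partial_rQ}{2Q}\Big)\frac{\mathfrak j^2}Q=-2\int Q^{-1/2}\,\mathfrak j^2\le0 .$$
We conclude that
$$3\|G_+\|^2+\tfrac32\|G_-\|^2+\tfrac32\|F_+\|^2+3\|F_-\|^2\le\big\langle G_-,6Q\Lambda g_-+3(\Lambda Q)g_-\big\rangle+9\langle F_-,J_+f_-\rangle.\tag{B.2}$$

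**Step 3. The range $\frac12\le\kappa\le2$.** Let $\delta_1=\frac{1-2\kappa}{1+\kappa}$ and $\delta_2=\frac{2-\kappa}{1+\kappa}$. In this range, $|\delta_1|,|\delta_2|\le1$. By (3.3),
$$3\omega f_-=(1+\kappa)(G_-+\delta_1G_+),\qquad3\omega g_-=(1+\kappa)(2F_-+\delta_2F_+).$$
So the identity $\langle f_-,\mathcal Mg_-\rangle=\langle\mathcal M^*f_-,g_-\rangle$ becomes
$$\langle G_-+\delta_1G_+,\mathcal Mg_-\rangle-\langle2F_-+\delta_2F_+,\mathcal M^*f_-\rangle=0 .$$
Add this to the left side of (B.2), and use
$$3\|G_+\|^2+\delta_1\langle G_+,\mathcal Mg_-\rangle\ge-\tfrac1{12}\|\mathcal Mg_-\|^2,\qquad\tfrac32\|F_+\|^2-\delta_2\langle F_+,\mathcal M^*f_-\rangle\ge-\tfrac16\|\mathcal M^*f_-\|^2 .$$
We obtain $\mathcal P_I(g_-)+\mathcal P_R(f_-)\le0$. By Lemma A.1, $f_-=g_-=0$. Then (B.2) gives $F=G=0$, and hence $f=g=0$. Thus $\mathcal K\cap[\frac12,2]=\emptyset$.

**Step 4. Bounds on $\omega$.** Let $\kappa$ range over a compact subset of $(0,\infty)$, and normalize $\|(f,g)\|=1$. Equation (3.3) gives $\|\nabla(f,g)\|^2\lesssim1+\omega$. So (B.1) gives $\omega\lesssim1+\sqrt\omega$, and $\omega$ is bounded above.

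Suppose that $\omega\to0$ along a sequence. Any weak $L^2$ limit of $(f,g)$ has the form $(C_1\Lambda\mathbf Q,C_2\Gamma\mathbf Q)$. By (3.3), $\langle Df,\Gamma\mathbf Q\rangle=\langle Dg,\Lambda\mathbf Q\rangle=0$. Since $m\ne0$, this forces $C_1=C_2=0$. Hence $F_-/\omega$ and $G_-/\omega$ tend weakly to zero.

By the first line of (A.1), $\|\mathcal A_ch\|_{L^2}\sim\|h\|_{H^2(\mathbb R)}$ for $c=1,2$. So the profiles $h$ of $f_-/\omega$ and $g_-/\omega$ tend weakly to zero in $H^2(\mathbb R)$. As $q$ decays, the right side of (B.2) is $o(\omega^2)$. The left side is comparable to $\omega^2$, a contradiction. Thus $\omega$ is bounded away from zero.

**Step 5. Discreteness.** Suppose that $\mathcal K$ accumulates at $\kappa_0>0$. By Steps 1 and 4, there are radial eigenvalues $(\kappa_n,\omega_n)\to(\kappa_0,\omega_0)$, with $\kappa_n\ne\kappa_0$ and $\omega_0>0$.

For complex $(\kappa,\omega)$ near $(\kappa_0,\omega_0)$, consider (3.3) as a system of ordinary differential equations in $r$. The solutions regular at the origin form a four-dimensional space which depends holomorphically on $(\kappa,\omega)$.

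At infinity, the characteristic exponents are $\pm\sqrt{\omega d_j}$ and $\pm i\sqrt{\omega d_j}$. For a small fixed $c>0$, two of them have real part below $-2c$, and the others have real part above $-c/2$. By this exponential dichotomy, the solutions which are $O(e^{-cr})$ form a two-dimensional space, which also depends holomorphically on $(\kappa,\omega)$.

The parameters for which the two spaces intersect nontrivially therefore form a complex analytic set. This set contains the points $(\kappa_n,\omega_n)$. So it contains a curve through $(\kappa_0,\omega_0)$ on which $\kappa$ is not constant. By the open mapping theorem, every $\kappa$ near $\kappa_0$ admits an exponentially decaying solution with $\omega$ near $\omega_0$. When $\kappa$ is real, this $\omega$ is real by (3.4). Hence $\mathcal K$ contains a neighborhood of $\kappa_0$.

The set of accumulation points of $\mathcal K$ is thus both open and closed in $(0,\infty)$. By Step 3 it does not contain $1$, so it is empty. ∎
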